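# The Chow rings of $\mathcal A_4$ and $\mathcal A_5$ are tautological

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the rational Chow ring of the moduli space $\mathcal A_g$ of principally polarized abelian varieties is generated by the Chern classes of the Hodge bundle for $g=4$ and $g=5$. This was known for $g\le3$ and is false for $g=6$.

## 1. Introduction

We work over $\mathbb C$, with rational coefficients. Let $\lambda_i=c_i(\mathbb E)$ be the Chern classes of the Hodge bundle on $\mathcal A_g$. Van der Geer [vdG1] showed that they generate the subring
$$R^*(\mathcal A_g)=\mathbb Q[\lambda_1,\dots,\lambda_g]/\big(\lambda_g,\ c(\mathbb E)c(\mathbb E^\vee)-1\big)\subset CH^*(\mathcal A_g).$$

**Previous results.**

- Van der Geer [vdG2] proved $CH^*(\mathcal A_g)=R^*(\mathcal A_g)$ for $g\le3$. Bishop [Bi] recently computed the integral Chow ring of $\mathcal A_3$.
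- Canning, Oprea and Pandharipande [COP] proved that $[\mathcal A_1\times\mathcal A_5]\notin R^*(\mathcal A_6)$. They also deduced from [HT] that for $g\le5$ all algebraic cycles are tautological *in cohomology*.
- Drakengren [Dr] reports a project with Canning and Iribar López aimed at the case $g=4$. I know of no completed proof for $g=4$, and of no announcement for $g=5$.

**Theorem A.** *For $g=4$ and $g=5$ we have $CH^*(\mathcal A_g)=R^*(\mathcal A_g)$, and the cycle class map is injective.*

Thus $6$ is the first dimension with a non-tautological Chow class. The values of the following classes were known under the assumption that they are tautological (see [COP], and Faber's computation quoted in [Dr]).

**Corollary.** *In the Chow ring,*
$$[\mathcal A_1\times\mathcal A_3]=20\lambda_3,\qquad[\mathcal A_1\times\mathcal A_4]=11\lambda_4,\qquad \mathrm{Tor}_*[\mathcal M_5^{ct}]=144\lambda_1\lambda_2-96\lambda_3 .$$

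The first two identities were expected in [COP]. The third answers [Dr, Question 3] for $g=5$. The socle and vanishing conjectures of [COP] for Noether–Lefschetz cycles also follow for $g\le5$.

Call a stack $X$ **good** if it has the Chow–Künneth generation property: $CH_*(X)\otimes CH_*(Y)\to CH_*(X\times Y)$ is surjective for every $Y$. Most of the paper proves the following.

**Theorem B.** *The stacks $\mathcal A_4$ and $\mathcal A_5$ are good. So is the stack $\mathcal R_6$ of connected étale double covers of genus $6$ curves.*

**Method.** We follow the strategy of Clader, Hu, Larson, Li and Lopez [CHLLL] for triple covers, which builds on [CL]. They stratify a space of admissible covers by products of spaces of covers with marked ramification. They then realize each factor as an open subset of the kernel of an evaluation map over a simple base.

We apply this to Beauville's admissible double covers, which map properly onto $\mathcal A_5$. Two further ingredients are needed.

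1. A finite Fourier transform exchanges marked branch points for marked points on an étale cover (§3).
2. Covers of plane sextics are described by linear conditions on symmetric matrices (§§4–5). For general covers this is the conic bundle model of Farkas and Verra [FV]. We need it for all covers, and then the evaluation map does not have constant rank. We show that all its rank loci are good.

Theorem B is purely geometric. To deduce Theorem A we use known results on the intersection cohomology of the Satake compactification. As in [COP], these rest on Arthur's classification, whose status is discussed in the introduction of [CPT].

## 2. Good stacks

Stacks are of finite type with affine stabilizers. Goodness depends only on the reduced structure, and we give all loci that structure. A *stratification* consists of the successive differences of a finite filtration by closed substacks. We use the following facts from [CL], often without comment.

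- Open substacks and products of good stacks are good. A stack stratified by good stacks is good. The stack $B\mathbb G_m$ is good.
- An affine bundle, or a gerbe banded by a finite group, is good if and only if its base is. Grassmann bundles and $\mathbb P^1$-fibrations over good stacks are good. Hence so are $PGL_2$-torsors, which are open in iterated $\mathbb P^1$-fibrations.
- The target of a proper surjection of Deligne–Mumford type from a good stack is good.
- $\overline{\mathcal M}_g$ is good for $2\le g\le5$. The stack $\mathcal M_{g,n}$ is good for $g=0$; for $g=1$, $n\le10$; for $g=2,3$, $n\le8$; and for $g=4$, $n\le4$. Stratifying by diagonals, so are the corresponding fibre powers of the universal curve.

**Lemma 2.1.** *If $P\to X$ is a torsor under a linear algebraic group $G$ and $P$ is good, then $X$ is good. Orbits of linear algebraic groups are good.*

*Proof.* Suppose $G=\mathbb G_m$. Then $CH_*(P\times Y)$ is the quotient of $CH_*(X\times Y)$ by the image of $c_1(P)$. So every class on $X\times Y$ is a sum of products plus $c_1(P)\cap\beta$, with $\beta$ of larger dimension. Descending induction on dimension proves the claim.

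In general, choose a Borel subgroup $B\subset G^0$ with unipotent radical $U$. The map factors as $P\to P/U\to P/B\to X$: a tower of affine bundles, a torus torsor, and a proper surjection. Finally, $G$ is good by the Bruhat decomposition, so $G/H$ is good. ∎

**Lemma 2.2.** *Let $u$ be a map of vector bundles on $X$ whose loci of constant rank are good. Then $\{(x,s):s\in\ker u_x\}$ is good.*

*Proof.* It is stratified by vector bundles over these loci. ∎

**Lemma 2.3.** *Suppose a linear algebraic group acts on a good irreducible variety, with all orbits of codimension at most $1$. Then every invariant locally closed subset is good.*

*Proof.* Such a subset is either open or a finite union of orbits. ∎

## 3. Double covers of curves of gonality at most three

Let $\mathcal H^n_{k,h}$ parametrize degree $k$ maps $D\to\mathbb P^1$ from smooth connected curves of genus $h$, with $n$ points of $D$. The points need not be distinct.

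**Lemma 3.1.** *The stack $\mathcal H^n_{k,h}$ is good in the following cases.*

- (a) *$k=2$, and either $n\le2h+3$, or $h\le1$ and $n\le8$.*
- (b) *$k\in\{3,4\}$ and $n\le2$.*
- (c) *$k=4$, $h\in\{2,3\}$ and $2h+n\le10$.*

*Proof.* (a) Write $D$ as $y^2=F$ in the total space of $\mathcal O(h+1)$. Up to $2h+3$ points in distinct fibres impose independent affine-linear conditions on $F$. So the locus where the points lie in distinct fibres is good. Its complement is a union of finite images of $\mathcal H^{n-1}_{2,h}$, and we use induction on $n$.

For $h=0$, the stack is an iterated $\mathbb P^1$-fibration over $\mathcal H^0_{2,0}$. For $h=1$, mark a ramification point. This gives a finite cover which is a $PGL_2$-torsor over the $n$-th fibre power of the universal elliptic curve.

(b) By [CE], $D$ lies in $\mathbb PV$ for a bundle $V$ of rank $k-1$ on $\mathbb P^1$. It is cut out by a section $s$ of $\mathrm{Sym}^3V\otimes\det V^\vee$ if $k=3$. If $k=4$, it is cut out by a section $s$ of $\mathrm{Sym}^2V\otimes V'^\vee$, where $V'$ has rank $2$ and $\det V'\cong\det V$.

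Stratify by splitting types and pass to the torsor of isomorphisms with split bundles. We obtain an open subset of $\{(p_1,\dots,p_n,s):s(p_i)=0\}$. By Lemmas 2.1 and 2.2, it suffices to show that $\mathrm{Aut}(V)\rtimes GL_2$ has finitely many orbits on $(\mathbb PV)^2$. Move the two base points to $(0,0)$ or $(0,1)$, and trivialize $V$ over $\mathbb A^1$. Constant triangular matrices are then automorphisms of $V$, and they have finitely many orbits on $(\mathbb P^{k-2})^2$.

(c) Modulo $PGL_2$, the stack is open in the stack of $n$-pointed curves with a $g^1_4$. Let $\mathcal C_h^m$ denote the $m$-th fibre power of the universal curve.

For $h=2$, pull back along the proper surjection $D^2\to\mathrm{Pic}^4D$, $(a,b)\mapsto K_D+a+b$. The result is a Grassmann bundle over $\mathcal C_2^{n+2}$.

For $h=3$, the canonical pencils form a $\mathbb P^2$-bundle over $\mathcal C_3^n$. The other pencils are complete. They form an open subset of the pointed universal $\mathrm{Pic}^4$, which is a proper image of $\mathcal C_3^{n+4}$. ∎

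Let $\mathcal M\subset\mathcal M_g$ be either the hyperelliptic locus ($g\ge2$) or the locus of non-hyperelliptic trigonal curves ($g\ge3$). Let $\mathcal R\to\mathcal M$ parametrize connected étale double covers $\tilde C\to C$. Let $\mathcal T$ be the smooth stack of degree $4$ covers $D\to P$ of a smooth rational curve, of the following kind.

- *Hyperelliptic case.* $D=D_1\sqcup D_2$, where the $D_i$ are connected double covers with disjoint branch loci and genera adding up to $g-1$. Put $\tilde C=D_1\times_PD_2$.
- *Trigonal case.* $D$ is smooth and connected of genus $g-1$, and no fibre is twice a divisor. Let $\tilde C$ be the curve of degree $2$ divisors contained in fibres.

In both cases a point of $\tilde C$ is a pair of points in a fibre. Taking the residual pair is a free involution $\iota$, and we put $C=\tilde C/\iota$. These are the classical constructions of all étale double covers of curves with a $g^1_2$ or $g^1_3$ ([Mu, §7], [Re], [Do, §2]). The stack $\mathcal T$ maps properly onto the stack of covers with a chosen pencil. Hence $\mathcal T\to\mathcal R$ is proper and surjective.

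**Lemma 3.2.** *If $2g+n\le12$, the $n$-th fibre power $\mathcal D^n$ of the universal curve $D$ over $\mathcal T$ is good.*

*Proof.* Choose an isomorphism $P\cong\mathbb P^1$. In the trigonal case we obtain an open subset of $\mathcal H^n_{4,g-1}$. In the hyperelliptic case we obtain a disjoint union of open subsets of products $\mathcal H^a_{2,h_1}\times\mathcal H^{n-a}_{2,h_2}$. Here $n\le8$, and $n\le6$ if some $h_i\ge2$. Apply Lemmas 3.1 and 2.1. ∎

For even $n>0$, let $\mathcal R_{g,n}$ parametrize $(C,p_1,\dots,p_n)\in\mathcal M_{g,n}$ with a double cover branched exactly at the $p_i$.

**Proposition 3.3.** *If $2g+n\le12$, the locus in $\mathcal R_{g,n}$ where $C$ has gonality at most $3$ is good. For $g\le4$ this locus is all of $\mathcal R_{g,n}$.*

*Proof.* Up to a $\mu_2$-gerbe, the cover is the isomorphism class of a line bundle $L$ with $L^2\cong\mathcal O(\sum p_i)$. For $g=0$ we get $\mathcal M_{0,n}$.

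For $g=1$, take $p_1$ as origin and write $L=\mathcal O(q+(\frac n2-1)p_1)$. Then $p_2,\dots,p_{n-1},q$ determine $p_n$. We get an open subset of the $(n-1)$-st fibre power of the universal elliptic curve, which is good since $n\le10$.

Let $g\ge2$, fix $\mathcal M$ as above, and let $X\subset\mathcal M_{g,n}$ be its preimage. Then $X$ is good. Indeed, it is open in $\mathcal M_{g,n}$ for $g=2$ and in the trigonal cases with $g=3,4$, and Lemma 3.1(a),(b) covers the other cases. Consider two finite étale covers of $X$:

- $\pi_1:X_1\to X$, parametrizing the square roots $L$;
- $X_2\to X$, parametrizing a connected étale double cover $\pi:\tilde C\to C$ with lifts $\tilde p_i$ of the $p_i$.

We must show that $X_1$ is good.

*The Fourier transform.* The kernel of $\mathrm{Nm}:J\tilde C\to JC$ has two components $P^+\ni0$ and $P^-$, and $\mathcal O(\tilde p-\iota\tilde p)\in P^-$. Let $\tau\in JC[2]$ define $\pi$. For $\mu\in JC[2]$, we have $\pi^*\mu\in P^+$ if and only if the Weil pairing $e_2(\mu,\tau)$ equals $1$ [Mu].

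Define a locally constant function $\epsilon=\pm1$ on $X_1\times_XX_2$ by
$$\pi^*L\big(-\textstyle\sum\tilde p_i\big)\in P^{\epsilon}.$$
It changes sign under each involution $\iota_j:\tilde p_j\mapsto\iota\tilde p_j$. Summing over a fibre of $X_2\to X$ gives
$$\sum_z\epsilon(L,z)\epsilon(L',z)=2^{n-1}\sum_{\tau\ne0}e_2(L'\otimes L^{-1},\tau)=2^{n-1}(2^{2g}\delta_{L,L'}-1).$$
Let $\Psi$ be the correspondence from $X_1$ to $X_2$ defined by $\epsilon$. For $\alpha\in CH_*(X_1\times Y)$ we obtain
$$2^{2g}\alpha=2^{1-n}\Psi^t\Psi\alpha+\pi_1^*\pi_{1*}\alpha .$$
Correspondences in the first factor preserve sums of product classes. The last term is such a sum, because $X$ is good. The class $\Psi\alpha$ is anti-invariant under every $\iota_j$. It therefore suffices to show that all such anti-invariant classes on $X_2\times Y$ are sums of products.

*Anti-invariant classes.* The stack $X_2$ is open in the $n$-th fibre power of $\tilde C$ over $\mathcal R$. Open restriction and proper surjective pushforward are surjective and commute with the $\iota_j$. So we may replace $X_2$ by the $n$-th fibre power of $\tilde C$ over $\mathcal T$.

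Let $\Phi$ be the relative correspondence from $\tilde C$ to $D$ sending a pair to the sum of its two points. Let $\rho:\tilde C\to P$ be the projection. On a general fibre of $\rho$ we have $\Phi^t\Phi(c)=\sum_{c'}|c\cap c'|\,c'$. Hence, as relative correspondences,
$$\Phi^t\Phi=1-\iota+\rho^*\rho_* .$$
Since $\rho\iota=\rho$, this acts as $2$ on anti-invariant classes. Applying it in each factor, every anti-invariant class is the image of a class on $\mathcal D^n\times Y$. Lemma 3.2 finishes the proof. ∎

## 4. Symmetric matrices and schemes of length four

A *quadratic sheaf* on an integral curve $\Gamma$ is a torsion-free sheaf $\eta$ of rank one with a symmetric pairing $\eta\times\eta\to\mathcal O_\Gamma$ that induces an isomorphism $\eta\cong\mathcal Hom(\eta,\mathcal O_\Gamma)$.

Fix $m$ and $\mathbf a=(a_1\le\dots\le a_r)$, and put $\mathcal E=\bigoplus\mathcal O_{\mathbb P^2}(-a_i)$. We use three spaces.

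- $Q_{m,\mathbf a}$ is the vector space of symmetric matrices $q:\mathcal E^\vee(-m)\to\mathcal E$ whose entries of degree zero vanish.
- $Q^\circ_{m,\mathbf a}$ is the space of pairs $(q,f)$ with $\det q$ irreducible of degree $m$ and $f\in\mathbb C^*\det q$. It is open in $Q_{m,\mathbf a}\times\mathbb G_m$.
- $\mathcal Z_{m,\mathbf a}$ is the stack of integral plane curves of degree $m$ with a quadratic sheaf $\eta$, such that $\bigoplus_nH^0(\eta(n))$ has minimal generators of degrees $\mathbf a$.

The next lemma is the classical theory of symmetric determinantal representations (see [Be2]), in the form we need.

**Lemma 4.1.** *Sending $(q,f)$ to $\operatorname{coker}q$, with the pairing given by the matrix $fq^{-1}$, defines a map $Q^\circ_{m,\mathbf a}\to\mathcal Z_{m,\mathbf a}$. This map is a composition of affine bundles and torsors under linear algebraic groups.*

*Proof.* Since $(q,fq^{-1})$ is a symmetric matrix factorization of $f$, the cokernel is a quadratic sheaf.

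Conversely, let $A=\mathbb C[x_0,x_1,x_2]$ and $M=\bigoplus H^0(\eta(n))$. Choose:

1. an equation $f$ of the curve;
2. minimal homogeneous generators of $M$;
3. a symmetric matrix $b$ of forms lifting their pairings.

The module $M$ is Cohen–Macaulay, so it has a minimal resolution $0\to P_1\xrightarrow{\partial}P_0\to M\to0$. We have $b\partial=fu$ for some $u:P_1\to P_0^\vee(-m)$, and $\partial^tu=u^t\partial$. Thus $(u,u^t)$ maps the resolution to its dual. It lifts the isomorphism
$$M\cong\mathrm{Hom}(M,A/f)=\mathrm{Ext}^1(M,A(-m))$$
given by the pairing. Both resolutions are minimal, so $u$ is an isomorphism. Then $q=\partial u^{-1}$ satisfies $bq=f\cdot\mathrm{id}$, so $q$ is a symmetric minimal presentation of $M$.

In particular $\mathbf a$ determines the Hilbert function of $M$. So $\mathbf a$ is specified by the dimensions of the $M_n$ and the ranks of the maps $A_1\otimes M_{n-1}\to M_n$, and it stratifies any family.

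On $\mathcal Z_{m,\mathbf a}$ the spaces $M_n$ and $M_n/A_1M_{n-1}$ form vector bundles. The choices of $f$ and of bases of the $M_n/A_1M_{n-1}$ form a torsor. The lifts of these bases, and then the lifts $b$, form affine bundles. The matrix $q$ is the unique solution of the linear equation $bq=f\cdot\mathrm{id}$, so it depends regularly on these choices. This identifies the space of choices with $Q^\circ_{m,\mathbf a}$. ∎

Now let $Z\subset\mathbb P^2$ be a curvilinear scheme of length $4$, and put $\Lambda=H^0(\mathcal O_Z)$. This is a quotient of $\mathbb C[t]$. It has finitely many ideals, each of which is cyclic and has cyclic dual. Consequently:

$(\dagger)$ *$\Lambda^\times$ has finitely many orbits on the lines, and on the hyperplanes, of any ideal of $\Lambda$.*

Choose an affine chart containing $Z$, and let $\Pi\subset\Lambda$ be the image of the affine-linear functions. It contains $1$ and generates $\Lambda$. If $Z$ is not contained in a line, then $\Pi$ is a hyperplane, and its $\Lambda^\times$-orbit determines the embedding up to $PGL_3$. So by $(\dagger)$ *there are finitely many such $Z$ up to projective equivalence.*

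**Lemma 4.2.** *Let $B$ be the variety of surjections $v:\mathcal E\to\mathcal O_Z$. Every locally closed subset of $B$ invariant under $\mathrm{Aut}(\mathcal E)\times\Lambda^\times$ is good.*

*Proof.* Write $v=(v_1,\dots,v_r)\in\Lambda^r$, and let $W_n\subset\Lambda$ be the image of $H^0(\mathcal E(n))$. Then $W_n\subset\Pi W_n\subset W_{n+1}$. Also $W_n=0$ for $n<a_1$, and $W_n=\Lambda$ for $n\ge a_r+3$.

Stratify $B$ by the dimensions of the $W_n$. Let $\Omega$ be the variety of chains with given dimensions satisfying $\Pi W_n\subset W_{n+1}$. The corresponding stratum of $B$ is open in the vector bundle $\bigoplus_iW_{a_i}$ over $\Omega$.

Two surjections from a graded free module onto the same graded module differ by an automorphism of the source. So the nonempty fibres over $\Omega$ are $\mathrm{Aut}(\mathcal E)$-orbits. It therefore suffices to show that every $\Lambda^\times$-invariant locally closed subset of $\Omega$ is good.

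Only finitely many chains consist of ideals. For any other chain, let $W=W_n$ be the first member that is not an ideal. Stratify by $n$ and by the preceding ideals. We have $\Pi W\supsetneq W$.

*Case $\dim W=1$ or $3$.* By $(\dagger)$ we may assume that $W$ ranges over one orbit. The later members contain $\Pi W$, and $\dim\Lambda/\Pi W\le2$. So they are determined by their dimensions and at most one point of $\mathbb P(\Lambda/\Pi W)$. The chains thus form an invariant subvariety of an orbit, or of an equivariant $\mathbb P^1$-bundle over an orbit. Lemma 2.3 applies.

*Case $\dim W=2$.* Each later member is $\Pi W$ or $\Lambda$, so $W$ determines the chain. We are reduced to invariant subsets of $\mathrm{Gr}(2,\Lambda)$.

A plane containing no unit is a hyperplane in a maximal ideal. Such planes form finitely many orbits by $(\dagger)$. Any other plane is $u\langle1,w\rangle$ with $u$ a unit. Its stabilizer is $\mathbb C^*$ unless $\langle1,w\rangle$ is a subalgebra, and then it is the unit group of that subalgebra. There are three possibilities.

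- $\langle1,w\rangle$ is not a subalgebra. These planes form an open subset of the $4$-dimensional Grassmannian, with $3$-dimensional orbits. Lemma 2.3 applies.
- $w$ can be chosen idempotent. This gives finitely many orbits.
- $w$ can be chosen in the ideal $\mathfrak n=\{w:w^2=0\}$, which has dimension at most $2$. These are the planes that contain a unit and meet $\mathfrak n$ nontrivially. They form an open subset of a Schubert variety of dimension at most $3$, with $2$-dimensional orbits. Lemma 2.3 applies. ∎

## 5. Covers of genus six with at most one node

Let $\mathcal B_g^*$ be the stack of covers $\tilde C\to C=\tilde C/\iota$ satisfying Beauville's condition $(*)$ [Be1]. This means that $C$ is stable of genus $g$, the curve $\tilde C$ is connected and nodal, the fixed points of $\iota$ are exactly the nodes, and $\iota$ preserves the branches at each node.

Let $\mathcal N\subset\mathcal B_6^*$ be the open substack where $C$ has at most one node. Such a $C$ is integral, since a double cover has an even number of branch points.

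Write $\mathcal O_{\tilde C}=\mathcal O_C\oplus\eta$. Then $\eta$ is a quadratic sheaf, and the cover is recovered as $\operatorname{Spec}(\mathcal O_C\oplus\eta)$. Condition $(*)$ is open. Hence membership in $\mathcal N$ is an open condition in families of integral curves with quadratic sheaves.

**Proposition 5.1.** *The stack $\mathcal N$ is good.*

### Step 1. Special curves

Let $\mathcal N^{sp}$ be the locus where $C$ has a torsion-free sheaf $M$ of rank one of one of the following types:

- $\deg M=3$ and $h^0(M)\ge2$;
- $\deg M=5$ and $h^0(M)\ge3$;
- $\deg M=6$, $h^0(M)\ge3$, and $M$ is not invertible.

This locus is closed, because the compactified Picard scheme is proper [AK].

Suppose $C$ is nodal. A non-invertible $M$ is the pushforward of a line bundle of degree $\deg M-1$ on the normalization. In genus $5$, Serre duality exchanges $g^2_5$'s and $g^1_3$'s. So the cover lies in $\mathcal N^{sp}$ exactly when the normalization of $C$ has gonality at most $3$. This locus is good by Proposition 3.3 for $\mathcal R_{5,2}$.

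The smooth curves in $\mathcal N^{sp}$ are hyperelliptic, trigonal, or plane quintics. The first two loci are good by Lemma 3.2 with $n=0$. For the third, choose a plane embedding and stratify by $\mathbf a$. The strata are open in the stacks $\mathcal Z_{5,\mathbf a}$, which are good by Lemma 4.1. Hence $\mathcal N^{sp}$ is good.

### Step 2. Plane models

Put $\mathcal N^\circ=\mathcal N\setminus\mathcal N^{sp}$. The relative Brill–Noether locus $W^2_6$ in the compactified Picard scheme is proper over $\mathcal N^\circ$. It is surjective, because smooth curves are dense and every smooth curve of genus $6$ has a $g^2_6$.

By the definition of $\mathcal N^{sp}$, every $M\in W^2_6$ is invertible and globally generated, with $h^0(M)=3$. By Lemma 2.1, it suffices to prove that the stack $\mathcal P$ of triples $(C,\eta,\phi)$ is good. Here $(C,\eta)\in\mathcal N^\circ$, and $\phi:C\to\mathbb P^2$ is nondegenerate of degree $6$.

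Put $\Gamma=\phi(C)$. The normalization of $C$ has gonality at least $4$. So either $\phi$ is a double cover of a smooth cubic, or $\phi$ is birational onto a sextic whose singular points all have multiplicity two. The second condition is open.

### Step 3. Double covers of cubics

Write $\phi_*\mathcal O_C=\mathcal O_\Gamma\oplus N^{-1}$, with $\deg N=5$, and put $V=\phi_*\eta$. The $N^{-1}$-component of the pairing is a symmetric form $\kappa:V\times V\to N^{-1}$, which is perfect by finite duality. The $\mathcal O_C$-module structure is a traceless $\kappa$-self-adjoint map $y:V\to V\otimes N$.

Conversely, $(V,N,\kappa,y)$ determines the curve $z^2=-\det y$, the sheaf $\eta$, and the pairing
$$a\cdot b=\kappa(ya,b)+\kappa(a,b)z.$$

The isotropic lines of $\kappa$ define an étale double cover $p:\Gamma'\to\Gamma$, possibly split. Giving $(V,N,\kappa)$ is equivalent to giving $\Gamma'$ and a line bundle $L$ on it of total degree $5$, with $V=p_*L^{-1}$ and $N=\mathrm{Nm}\,L$. In an isotropic basis $y$ is off-diagonal, so $y\in H^0(\Gamma',L^2)$. This is a form of the bigonal construction [Do].

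Since $\det y\ne0$, on each component of $\Gamma'$ either $\deg L>0$ or $L^2$ is trivial. On each resulting locus of triples $(\Gamma,\Gamma',L)$, the spaces $H^0(L^2)$ form a vector bundle. Our part of $\mathcal P$ is a disjoint union of open subsets of these bundles. It remains to show that the bases are good.

If $\Gamma'$ is split and $L$ has degrees $(d_1,d_2)=(1,4)$ or $(2,3)$, write $L=(\mathcal O(d_1p_1),\mathcal O(d_2p_2))$. The base is then a finite image of $B\mathbb G_m^2$ times the space of smooth cubics with two points. That space is good by Lemma 2.2.

Otherwise $\Gamma'$ is connected, or $L$ has degrees $(0,5)$ with a $2$-torsion first factor. The Legendre family $\mathcal L\to\mathbb A^1\setminus\{0,1\}$ gives a finite surjection from $PGL_3\times(\mathbb A^1\setminus\{0,1\})$ onto the space of smooth cubics. After this base change, the $2$-torsion bundles are defined, and the connected covers $\Gamma'$ are quotients of $[2]:\Gamma\to\Gamma$. Write the degree $5$ bundle as $\mathcal O(5p)$. The base is then a finite union of finite images of $PGL_3\times\mathcal L\times B\mathbb G_m^j$, with $j\le2$. These are good, because $\mathcal L$ is open in a smooth projective rational surface.

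### Step 4. Sextics

Suppose now that $\phi$ is birational. We regard sheaves on $C$ as sheaves on $\Gamma$.

At a singular point, $\Gamma$ has formal equation $f=y^2-x^j$. Put $R=\mathbb C[[x]]$. The completion of $\mathcal O_C$ is a free $R$-algebra of rank two containing $y$. So for some $k$ with $0\le2k\le j$,
$$\mathcal O_\Gamma=R\oplus Ry,\qquad\mathcal O_C=R\oplus Rz,\qquad z=y/x^k. \tag{1}$$
The conductor is $x^k\mathcal O_C$. It defines a subscheme $Z\subset\mathbb P^2$ with local ideal $I=(x^k,y)$.

The scheme $Z$ is curvilinear of length $p_a(\Gamma)-p_a(C)=4$. It is the support of the cyclic module $\mathcal O_C/\mathcal O_\Gamma$, so it varies in a flat family. Since $f\in I^2$, Bézout's theorem shows that $Z$ lies on no line.

By §4 there are finitely many $PGL_3$-orbits of such $Z$. By Lemma 2.1, it suffices to fix $Z$ and prove that the corresponding locus $\mathcal P_Z\subset\mathcal P$ is good.

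### Step 5. Descending $\eta$ to the sextic

In the notation of (1), the $z$-coefficient of the pairing is a perfect symmetric form on the free rank two $R$-module $\eta$. Thus $\eta/I\eta$ is a free $\mathcal O_Z$-module of rank two. It carries a perfect symmetric form with values in the invertible $\mathcal O_Z$-module $\mathcal O_C/\mathcal O_\Gamma$.

Let $\mathcal P'_Z\to\mathcal P_Z$ parametrize the isotropic rank one summands $T\subset\eta/I\eta$. There are two at each point of $Z$, so this is a finite étale cover. It suffices to prove that $\mathcal P'_Z$ is good.

Let $\eta'\subset\eta$ be the preimage of $T$. Locally we can choose a hyperbolic $R$-basis $e_1,e_2$ of $\eta$ with $\eta'=Re_1\oplus Rx^ke_2$. Products of elements of $\eta'$ lie in $\mathcal O_\Gamma$, and their $y$-coefficient is a perfect form over $R$. Hence $\eta'$ is a quadratic sheaf on $\Gamma$.

### Step 6. The linear model

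Stratify $\mathcal P'_Z$ by the generator degrees $\mathbf a$ of $\eta'$. Over one stratum, let $\mathcal U$ parametrize a presentation $(q,f)$ of $\eta'$ as in Lemma 4.1, together with an isomorphism $T\cong\mathcal O_Z$. By Lemmas 4.1 and 2.1, it suffices to prove that $\mathcal U$ is good. A point of $\mathcal U$ gives a surjection
$$v:\mathcal E\to\eta'\to T\cong\mathcal O_Z .$$

For any surjection $v\in B$, let $Q(v)\subset Q_{6,\mathbf a}$ be the subspace defined near $Z$ by
$$q\tilde v\equiv0\pmod I,\qquad\tilde v^{\,t}q\tilde v\equiv0\pmod{I^2}. \tag{2}$$
Here the column vector $\tilde v$ is a lift of $v$. Given the first condition, the second does not depend on the lift. The space $Q(v)$ is the kernel of a linear map depending regularly on $v$, and $\dim Q(v)$ is invariant under $\mathrm{Aut}(\mathcal E)\times\Lambda^\times$. By Lemmas 4.2 and 2.2,
$$\mathcal V=\{(v,q):v\in B,\ q\in Q(v)\}$$
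is good. The following claim therefore completes the proof of Proposition 5.1.

**Claim.** *The map $(v,q,f/\det q)$ identifies $\mathcal U$ with an open subset of $\mathcal V\times\mathbb G_m$.*

*Points of $\mathcal U$ satisfy (2).* Work in the coordinates (1), and put $b=fq^{-1}$. Write $\bar\gamma\in\eta'$ for the class of a local section $\gamma$ of $\mathcal E$. Then $\bar\gamma\in I\eta$ if and only if $\gamma^t\tilde v\in I$.

Since $v$ kills the image of the symmetric matrix $q$, we can write $q\tilde v=x^k\alpha+y\beta$. This is the first condition. Multiplying by $b$ gives
$$(y^2-x^j)\tilde v=x^kb\alpha+yb\beta .$$
Hence $b\beta=y\tilde v+x^kw$ for some vector $w$. For $\bar\gamma\in I\eta=x^k\eta$ we obtain
$$\bar\beta\cdot(x^{-k}\bar\gamma)=z\,\gamma^t\tilde v+\gamma^tw\in\mathcal O_\Gamma .$$
So $\bar\beta\cdot\eta$ is an $\mathcal O_C$-submodule of $\mathcal O_\Gamma$, and it lies in the conductor $x^k\mathcal O_C$. Since the pairing is perfect, $\bar\beta\in I\eta$. Then also $\bar\alpha=-z\bar\beta\in I\eta$. Therefore
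$$\tilde v^tq\tilde v=x^k\alpha^t\tilde v+y\beta^t\tilde v\in I^2 .$$

*The inverse construction.* Let $\sigma:S\to\mathbb P^2$ be the blow-up of $Z$. Since $Z$ is a local complete intersection, $S$ is Gorenstein and the exceptional divisor $E$ is a $\mathbb P^1$-bundle over $Z$. Moreover
$$R\sigma_*\mathcal O_S=\mathcal O,\qquad R\sigma_*\mathcal O_E(E)=0,\qquad\omega_S=\sigma^*\omega_{\mathbb P^2}(E),\qquad E^2=-4 .$$

Given $(v,q)\in\mathcal V$ and $f$, let $\mathcal E'=\ker(\sigma^*\mathcal E\to\mathcal O_E)$, a vector bundle. In a local basis with $\tilde v=(1,0,\dots,0)^t$, condition (2) says that $q_{1i}\in I$ for all $i$ and $q_{11}\in I^2$. So $\sigma^*q$ extends to a symmetric map $q':\mathcal E'^\vee(-6)\to\mathcal E'$. Its determinant is $\sigma^*(\det q)/e^2$, where $e$ is an equation of $E$. Define
$$C=\{\det q'=0\},\qquad\eta=(\operatorname{coker}q')(E),\qquad\eta'=\operatorname{coker}q .$$
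The matrix $fq'^{-1}$ gives a perfect pairing $\eta\times\eta\to\mathcal O_C$. Impose the open conditions that $\det q$ is irreducible, $C$ is integral, and $(C,\eta)\in\mathcal N^\circ$.

By adjunction, $\omega_C=\sigma^*\omega_\Gamma(-E)$, so the conductor of $C\to\Gamma$ is $I\mathcal O_C$. The conductor scheme is therefore contained in $Z$. Both have length $4$, so they are equal.

The sequence $0\to\sigma^*\mathcal E^\vee\to\mathcal E'^\vee\to\mathcal O_E(E)\to0$ gives $R\sigma_*\mathcal E'^\vee=\mathcal E^\vee$. Also $\sigma_*\mathcal E'=\ker v$. Pushing forward the resolution of $\operatorname{coker}q'$ yields
$$I\eta=\ker(v:\eta'\to\mathcal O_Z). \tag{3}$$
The inclusion $\sigma^*\mathcal E\subset\mathcal E'(E)$ induces a map $\eta'\to\eta$. Off $Z$ it is an isomorphism preserving the pairings. Since $\eta'$ is torsion-free, it is injective and preserves the pairings everywhere.

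By (3), $T=\eta'/I\eta\cong\mathcal O_Z$. This is a summand of $\eta/I\eta$, because $\mathcal O_Z$ is self-injective. It is isotropic, because $\eta'\cdot\eta'\subset\mathcal O_\Gamma$. We have constructed a point of $\mathcal U$ with the given $(v,q,f)$.

Finally, start from a point of $\mathcal U$. Then $\det q'=0$ is the curve $z^2=x^{j-2k}$ of (1), and (3) recovers $I\eta$, hence $\eta$. So the two constructions are mutually inverse. Both work in families, which proves the claim. ∎

## 6. Proof of Theorem B

The stack $\mathcal R_6$ is open in $\mathcal N$, so it is good.

We use the following results of Beauville [Be1, §§5–6]; see also [DS, Part I]. The stack $\mathcal B_g$ of allowable double covers contains $\mathcal B_g^*$ as an open substack. The Prym map $\mathcal B_g\to\mathcal A_{g-1}$ is proper, and it is surjective for $g\le6$. The Prym variety of a cover outside $\mathcal B_g^*$ is a Jacobian or is decomposable.

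Stratify $\mathcal B_g^*$ by the dual graph of $C$. By gluing ramification points, each stratum of singular curves is a proper image of a product $\prod_v\mathcal R_{g_v,n_v}$. Here each $n_v$ is positive and even, each $2g_v-2+n_v$ is positive, and
$$\sum_v(2g_v-2+n_v)=2g-2 .$$
For $g\le6$ this gives $2g_v+n_v\le12$. It also gives $g_v\le4$, except for the one-nodal stratum in genus $6$. By Propositions 3.3 and 5.1, $\mathcal B_6^*$ is good, and so is the locus of singular covers in $\mathcal B_5^*$.

Let $\mathcal J_g\subset\mathcal A_g$ be the union of the images of the proper maps from $\mathcal M_g^{ct}$ and from the products $\mathcal A_i\times\mathcal A_{g-i}$, $0<i<g$. For $g\le5$, it is good provided $\mathcal A_i$ is good for all $i<g$. Since $\mathcal A_1=\mathcal M_{1,1}$ and $\mathcal J_g=\mathcal A_g$ for $g=2,3$, these three stacks are good.

*The case $g=4$.* The Prym map on $\mathcal R_{3,4}$, which has dimension $10$, is generically finite ([NR], [BCV]). Gluing the four ramification points in pairs gives a singular cover in $\mathcal B_5^*$ with isogenous Prym variety. Isogeny classes are countable, so these covers dominate the $10$-dimensional stack $\mathcal A_4$.

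The closed locus of singular covers in $\mathcal B_5$ therefore maps properly onto $\mathcal A_4$. In that locus, the preimage of $\mathcal A_4\setminus\mathcal J_4$ is an open subset of the singular covers in $\mathcal B_5^*$, so it is good. Hence $\mathcal A_4\setminus\mathcal J_4$ is good, and so is $\mathcal A_4$.

*The case $g=5$.* Now $\mathcal J_5$ is good. The preimage of its complement in $\mathcal B_6$ is open in $\mathcal B_6^*$, so the complement is good. Hence $\mathcal A_5$ is good. ∎

## 7. Proof of Theorem A

Call $\bigoplus_jW_jH^j$ the *pure cohomology* of a smooth Deligne–Mumford stack. Let $\mathbb V_\mu$ be the local system on $\mathcal A_h$ of highest weight $\mu$. We need two known facts.

**(H1)** *For $h\le5$, the pure cohomology of $\mathcal A_h$ is generated by the $\lambda$ classes.* This follows from [HT, Theorems 17 and 32], as explained in the introduction of [COP].

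**(H2)** *If $\mu\ne0$ and $h+\mu_1\le5$, then $IH^*(\mathcal A_h^{Sat},\mathbb V_\mu)=0$.*

To see (H2), recall from [CPT, §2] that this group is a sum over parameters $\bigoplus\pi_i[d_i]$ with infinitesimal character $\{0,\pm(\mu_1+h),\dots,\pm(\mu_h+1)\}$. Each $\pi_i$ is a level one algebraic cuspidal representation, here of motivic weight at most $10$. So each $\pi_i$ is trivial, by [ChL, Theorem F]. The weights are distinct integers, so the parameter must be $[2h+1]$. This forces $\mu=0$.

Fix $g\in\{4,5\}$. Let $\overline{\mathcal A}$ be a smooth projective toroidal compactification of the stack $\mathcal A_g$, with boundary $\partial$.

**Lemma 7.1.** *The lowest weight part $W_{-j}H_j(\partial)$ is spanned by classes of algebraic cycles.*

*Proof.* Let $\pi:\mathcal X_h^s\to\mathcal A_h$ be the $s$-th fibre power of the universal abelian variety, with $h+s=g$. Its Leray spectral sequence degenerates. The sheaves $R^i\pi_*\mathbb Q=\bigwedge^i(\mathbb V^{\oplus s})$ are sums of Tate twists of systems $\mathbb V_\mu$ with $\mu_1\le s$.

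The lowest weight part of $H^*(\mathcal A_h,\mathbb V_\mu)$ is the image of $IH^*(\mathcal A_h^{Sat},\mathbb V_\mu)$. By (H2), only the constant summands contribute to the pure cohomology of $\mathcal X_h^s$. By the invariant theory of $\mathrm{Sp}_{2h}$, these summands are spanned by products of theta and Poincaré divisor classes. Together with (H1), this shows that the pure cohomology of $\mathcal X_h^s$ is algebraic.

The boundary is stratified by finite quotients of split torus torsors over the $\mathcal X_h^{g-h}$ [FC, Chapter IV]. Such a torsor is open in a vector bundle, so its pure cohomology is algebraic. The same then holds for its finite quotients.

Finally, for $X'\subset X$ closed, the sequence
$$W_{-j}H_j^{BM}(X')\to W_{-j}H_j^{BM}(X)\to W_{-j}H_j^{BM}(X\setminus X')\to0$$
is exact and compatible with excision for Chow groups. Induction on the strata proves the lemma. ∎

*Proof of Theorem A.* Let $\alpha\in CH_k(\mathcal A_g)$ be homologically trivial, and extend it to $\bar\alpha\in CH_k(\overline{\mathcal A})$. The homology class of $\bar\alpha$ comes from $H_{2k}(\partial)$. By strictness of the weight filtration, it comes from $W_{-2k}H_{2k}(\partial)$. By Lemma 7.1 we may subtract a cycle supported on $\partial$ and assume that $\bar\alpha$ is homologically trivial.

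We now decompose the diagonal, in the manner of Bloch and Srinivas. By Theorem B, the graph of the inclusion $\mathcal A_g\to\overline{\mathcal A}$ equals $\sum_ia_i\times b_i$ in $CH_*(\mathcal A_g\times\overline{\mathcal A})$. Applying this correspondence to $\bar\alpha$ gives
$$\alpha=\sum_i\deg(b_i\cdot\bar\alpha)\,a_i=0 .$$
So the cycle class map of $\mathcal A_g$ is injective. Its image lies in the pure cohomology, which by (H1) is the image of $R^*(\mathcal A_g)$. Hence $CH^*(\mathcal A_g)=R^*(\mathcal A_g)$. ∎
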